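\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{defe}{Definition}
\def\eps{\varepsilon}
\def\cS{\mathcal S}
\def\cN{\mathcal N}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nw}{nw}
\DeclareMathOperator{\se}{se}

\title{NUCLEAR KERNELS, SETS OF WIDTH TWO\\ AND THE DISTANCE FORMULA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Arveson's classical formula says that the distance from an operator to the
triangular operators equals the supremum of the norms of its rectangular
corners. Dually, a nuclear kernel vanishing on a triangle is an absolutely
convergent sum of rank one kernels vanishing there. We show that for the
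intersection of two triangles the formula can fail with every constant, and we
determine exactly when it does. The only obstruction is the presence of
arbitrarily deep binary trees in the matrix distribution of the set. In
particular, reflexive algebras with commutative lattices of finite width need
not be hyperreflexive. The tensor product of two nest algebras is
hyperreflexive if and only if one of the nests is finite, and the distance
constant of the tensor square of the triangular $n\times n$ matrices is of
exact order $\log n$.
\end{abstract}

\section{Introduction. Nuclear kernels, Arveson's formula.}

\subsection{Nuclear kernels vanishing on a set}

Let $(X,\mu)$ and $(Y,\nu)$ be standard probability spaces; atoms are allowed.
A \emph{nuclear kernel} is a function
\begin{equation}\label{kernel}
K(x,y)=\sum_i a_i(x)b_i(y),\qquad \sum_i\|a_i\|_{L^2}\|b_i\|_{L^2}<\infty .
\end{equation}
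Vershik, Zatitskiy and Petrov \cite{VZP1,VZP2} explain the existence of traces
of such kernels on sets of measure zero by their virtual continuity. In
operator theory this property is called $\omega$-continuity \cite{EKS}. It
makes $K$ well defined on a product $X'\times Y'$ of sets of full measure. We
say that $K$ \emph{vanishes on} $Z\subset X\times Y$ if it is zero on the
intersection of $Z$ with some such product.

In the theory of \cite{VZP1} the size of a set, its thickness, is computed from
the rectangles lying in its complement. It is natural to ask whether rectangles
also suffice for the nuclear norm. If $K$ vanishes on $Z$, can the series
\eqref{kernel} be chosen so that each of its terms vanishes on $Z$? The dual
form of this question uses the following notion.

\begin{defe}
For a bounded operator $T\colon L^2(Y)\to L^2(X)$ put
$$
\beta_Z(T)=\sup\{\|\chi_AT\chi_B\|\colon A,B\text{ measurable},\
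(A\times B)\cap Z=\varnothing\}.
$$
Let $\cS(Z)=\{T\colon\beta_Z(T)=0\}$ be the space of operators supported on
$Z$. The \emph{distance constant} $\kappa(Z)$ is the least $\kappa$ such that
$$
\dist(T,\cS(Z))\le\kappa\,\beta_Z(T)\quad\text{for all }T.
$$
If there is no such number, we put $\kappa(Z)=\infty$.
\end{defe}

The inequality $\beta_Z(T)\le\dist(T,\cS(Z))$ always holds. All our sets $Z$
will be virtually closed: their complements are countable unions of
rectangles. For such sets $\kappa(Z)$ is the usual hyperreflexivity constant
of $\cS(Z)$, see \cite{A1,A3,EKS}. The space $\cS(Z)$ is called
\emph{hyperreflexive} if $\kappa(Z)<\infty$.

Let $\cN(Z)$ be the closed span, in the nuclear norm, of the rank one kernels
vanishing on $Z$. The following duality is well known \cite{A3,L}.

\begin{proposition}\label{duality}
We have $\kappa(Z)<\infty$ if and only if every $K\in\cN(Z)$ has a
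representation \eqref{kernel} in which all terms vanish on $Z$.
\end{proposition}

\begin{proof}
The annihilator of $\cN(Z)$ is $\cS(Z)$. So the norm of $T$ as a functional on
$\cN(Z)$ equals $\dist(T,\cS(Z))$. Let $\Omega$ be the set of rank one kernels
of norm one vanishing on $Z$. The summation map $\ell^1(\Omega)\to\cN(Z)$ is
onto if and only if its adjoint is bounded below. The image of $T$ under this
adjoint has norm $\beta_Z(T)$.
\end{proof}

\subsection{The distance formula for a triangle}

A set of the form $\{(x,y)\colon f(x)\le g(y)\}$, with real measurable $f$ and
$g$, is called a \emph{triangle}.

\begin{theorem}[Arveson \cite{A2}; see also \cite{D}]\label{arveson}
If $Z$ is a triangle, then $\dist(T,\cS(Z))=\beta_Z(T)$ for all $T$. The same
is true for operators between spaces of Hilbert space valued functions.
\end{theorem}

The theorem is usually stated for nest algebras, that is, for $X=Y$ and $f=g$.
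The general case is a corner of the nest algebra on $X\sqcup Y$.

Davidson and Power \cite{DP} constructed an algebra $\cS(Z)$ that is not
hyperreflexive; see also \cite{L}. They take growing tensor powers of a finite
example, and the number of inequalities defining the set grows with the power.

Finite intersections of triangles are called sets \emph{of finite width}, and
they behave much better than general sets. For such $Z$ the space $\cN(Z)$
contains \emph{all} nuclear kernels vanishing on $Z$. This is Arveson's
synthesis theorem \cite{A1}, in the form given in \cite{ST,T}. As far as we
know, it has remained an open question whether finite width implies
hyperreflexivity, even for the tensor product of two nest algebras. For known
positive results and values of distance constants see \cite{D,DO,DL,ELT}.

We answer this question in the negative and describe all hyperreflexive
intersections of two triangles.

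\section{Sets of width two}

\subsection{Definitions, the main theorem and first examples}

A \emph{set of width two} is a set
\begin{equation}\label{Z}
Z=\{(x,y)\colon f_1(x)\le g_1(y),\ f_2(x)\le g_2(y)\}
\end{equation}
with real measurable $f_i,g_i$. If $X=Y$ and $f_i=g_i$, then $\cS(Z)$ is the
algebra of operators leaving two commuting nests invariant. Every such algebra
on a separable Hilbert space arises in this way.

A subset $E\subset I\times J$ of a product of finite sets is called a
\emph{pattern}. We identify it with a zero-one matrix with rows $I$ and
columns $J$. Submatrices are understood up to permutations of rows and
columns.

Let $D_k$ be the incidence matrix of the binary tree of depth $k$. Its rows
are the binary words of length $k$, and its columns are the binary words of
length at most $k$. An entry equals $1$ when the column is a prefix of the
row. Thus $D_0=(1)$, and $D_{k+1}$ consists of two diagonal copies of $D_k$
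and a column of ones.

\begin{defe}
Choose points $x_1,x_2,\dots\in X$ and $y_1,y_2,\dots\in Y$ at random and
independently. The \emph{depth} $d(Z)$ is the supremum of those $k$ for which
the matrix $(\chi_Z(x_i,y_j))$ contains $D_k$ or its transpose with positive
probability. If there is no such $k$, we put $d(Z)=0$.
\end{defe}

So the depth depends only on the matrix distribution of $\chi_Z$ in the sense
of \cite{VZP1}. Our main result is the following criterion.

\begin{theorem}\label{main}
Let $Z$ be a set of width two. Then $\cS(Z)$ is hyperreflexive if and only if
$d(Z)<\infty$. Moreover,
$$
\kappa(Z)\le 2000\,(d(Z)+1).
$$
If $\mu$ and $\nu$ have no atoms, then also $\kappa(Z)\ge c\,d(Z)^{1/10}$ with
an absolute constant $c>0$.
\end{theorem}

A triangle has depth $0$, and so does the diagonal of $[0,1]^2$. A strip
$\{|x-y|\le h\}$ has depth at most $1$. The incidence relation $a\le x\le b$
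between points $x$ and subintervals $[a,b]$ of $[0,1]$ has infinite depth. So
does the coordinatewise order on the unit square. In all these examples the
measures are Lebesgue measures. Theorem~\ref{tensor} below shows that the
linear upper bound is best possible up to a constant factor.

We first treat patterns. For them $\beta_E$, $\cS(E)$ and $\kappa(E)$ refer to
scalar matrices. We write $\kappa^*(E)$ for the least constant that works for
all block matrices $T\colon\bigoplus_{y\in J}H_y\to\bigoplus_{x\in I}H'_x$
with arbitrary Hilbert spaces. Passing to a submatrix does not increase these
constants, and transposition does not change them. A pattern is a triangle if
and only if its columns, as subsets of $I$, are linearly ordered by inclusion.
In this case $\kappa^*\le1$ by Theorem~\ref{arveson}.

\subsection{Two lower estimates}

Let $N$ be even and $\Sigma=\{0,\dots,N-1\}$. For $a\in\Sigma$ put
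$w_a=(\cos\frac{\pi a}N,\sin\frac{\pi a}N)$, and let $\bar a\in\Sigma$ be the
letter with $|a-\bar a|=N/2$. Since
$\sum_a|(\zeta,w_a)|^2=\frac N2|\zeta|^2$ for $\zeta\in\mathbb C^2$, the matrix
$$
P(a,b)=\tfrac2N\,(w_a,w_b)
$$
is an orthogonal projection. Its range consists of the functions
$a\mapsto(\zeta,w_a)$, and $P(a,\bar a)=0$.

On $\ell^2(\Sigma^L)$ let $P_j$ act as $P$ in the $j$-th coordinate. Put
$$
Q_j=P_{j+1}P_{j+2}\cdots P_L,\qquad 0\le j\le L.
$$
These are orthogonal projections, and $Q_0\le Q_1\le\dots\le Q_L=1$. A
\emph{cylinder of length $j$} is a set of words with prescribed first $j$
letters. The operator $Q_j$ acts separately in each cylinder of length $j$.
Also,
\begin{equation}\label{zero}
Q_0(x,y)=0\quad\text{if }x_j=\bar y_j\text{ for some }j.
\end{equation}

The next lemma already answers the finite width question. For $N=4$ the matrix
$P$ is the standard example of a positive matrix supported on a $4$-cycle that
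is not a sum of positive rank one matrices supported there \cite{AHMR}. The
loss of a fixed factor at every scale is an idea familiar from the fractal
uncertainty principle \cite{DJ}.

\begin{lemma}\label{lex}
There are two strict linear orders on a set of $4^L$ elements whose
intersection $E$ satisfies $\kappa(E)\ge(L+1)/173$.
\end{lemma}

\begin{proof}
Take $N=4$. Order the letters in the two ways $0,2,1,3$ and $1,3,0,2$, and
take the corresponding lexicographic orders on $\Sigma^L$. Then $(x,y)\in E$
if and only if $x\ne y$ and, at the first position where the words differ,
their letters form one of the pairs $(0,2)$, $(1,3)$. Put
$$
T=Q_0+Q_1+\dots+Q_L .
$$
For $S\in\cS(E)$ we have $\tr(SQ_0)=0$ by \eqref{zero}, while
$\tr(TQ_0)=(L+1)\tr Q_0$. Hence $\dist(T,\cS(E))\ge L+1$.

Let $A\times B$ be a nonempty rectangle disjoint from $E$. Call a cylinder
\emph{mixed} if it meets both $A$ and $B$. Let $M_k$ be the union of the mixed
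cylinders of length $k$, so that $\Sigma^L=M_0\supset\dots\supset M_L$. Put
$M_{L+1}=\varnothing$.

Two cylinders of length $k$ with the same first $k-1$ letters and with last
letters $a$, $\bar a$ cannot both be mixed, since $A\times B$ would then meet
$E$. Any principal submatrix of $P$ that does not use both letters of a pair
$a,\bar a$ has norm at most
$$
\tfrac12\bigl(1+\tfrac1{\sqrt2}\bigr)=\gamma^2,\qquad\gamma=\cos\tfrac\pi8 .
$$
Let $\varphi$ be supported on $M_k$, $k\ge1$. Fixing all coordinates except
the $k$-th, we see that $\|P_k\varphi\|\le\gamma\|\varphi\|$ and that
$P_k\varphi$ is supported on $M_{k-1}$. The projections $P_i$ commute, so
iteration gives
\begin{equation}\label{decay}
\|Q_j\varphi\|\le\|P_{j+1}\cdots P_k\varphi\|\le\gamma^{k-j}\|\varphi\|,
\qquad j\le k.
\end{equation}

Now let $\xi$ and $\eta$ be supported on $A$ and $B$ respectively. Denote by
$\xi_k,\eta_k$ their restrictions to $M_k\setminus M_{k+1}$. On a cylinder
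that is not mixed, one of the functions $\xi,\eta$ is zero. Therefore, by
\eqref{decay},
\begin{align*}
|(Q_j\eta,\xi)|&=\Bigl|\Bigl(Q_j\sum_{k\ge j}\eta_k,\
Q_j\sum_{k\ge j}\xi_k\Bigr)\Bigr|\\
&\le\Bigl(\sum_{k\ge j}\gamma^{k-j}\|\eta_k\|\Bigr)
\Bigl(\sum_{k\ge j}\gamma^{k-j}\|\xi_k\|\Bigr).
\end{align*}
Convolution with $(\gamma^i)_{i\ge0}$ has norm at most $(1-\gamma)^{-1}$ in
$\ell^2$. Summing over $j$ and using the Cauchy--Schwarz inequality, we get
$|(T\eta,\xi)|\le(1-\gamma)^{-2}\|\eta\|\|\xi\|$. Thus
$\beta_E(T)\le(1-\gamma)^{-2}<173$.
\end{proof}

For the criterion we need to know that trees alone are an obstruction.

\begin{lemma}\label{tree}
Let $N=2^m$, $m\ge1$. By deleting and repeating columns of $D_{mN^4}$ one can
obtain a pattern $E$ with $\kappa(E)\ge\frac23\sqrt N$. Moreover,
$\kappa(D_k)\to\infty$ as $k\to\infty$.
\end{lemma}

\begin{proof}
We start with an inequality for a single coordinate. If
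$\varphi\in\ell^2(\Sigma)$ vanishes on $W\subset\Sigma$, then
\begin{equation}\label{onestep}
\sum_{a\in W}|P\varphi(\bar a)|^2\le
\frac2N\|\varphi\|^2+\frac{N^3}4\|\varphi-P\varphi\|^2 .
\end{equation}
For $|W|\le1$ this holds because the diagonal entries of $P$ equal $2/N$.
Otherwise take distinct $a,b\in W$ and write
$P\varphi(\cdot)=(\zeta,w_{\cdot})$. Then
$$
\|\varphi-P\varphi\|^2\ge|(\zeta,w_a)|^2+|(\zeta,w_b)|^2
\ge\bigl(1-\cos\tfrac\pi N\bigr)|\zeta|^2
\ge\frac2{N^2}|\zeta|^2=\frac4{N^3}\|P\varphi\|^2,
$$
and \eqref{onestep} follows.

Put $L=N^4$. The rows of $E$ are the words $x\in\Sigma^L$. The columns are the
pairs $(j,y)$ with $1\le j\le L$ and $y\in\Sigma^L$. The column $(j,y)$ is the
indicator of the cylinder $(y_1,\dots,y_{j-1},\bar y_j)$. Writing each letter
with $m$ binary digits, we see that it is a column of $D_{mL}$.

Consider the block rows
$$
T=(Q_0,Q_1,\dots,Q_{L-1}),\qquad H=(Q_0,Q_0,\dots,Q_0).$$
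By \eqref{zero}, $H$ vanishes on $E$. Its nuclear norm is $\sqrt L\tr Q_0$,
and $\tr(TH^*)=L\tr Q_0$. Hence $\dist(T,\cS(E))\ge\sqrt L=N^2$.

Let $A\times B$ be disjoint from $E$, let $\xi$ be supported on $A$, and put
$B_j=\{y\colon(j,y)\in B\}$. The function $Q_j\xi$ vanishes on every cylinder
of length $j$ that misses $A$. For $y\in B_j$ the cylinder
$(y_1,\dots,y_{j-1},\bar y_j)$ is one of these. Apply \eqref{onestep} to
$Q_j\xi$ in the $j$-th coordinate and sum over the other coordinates. Since
$P_jQ_j=Q_{j-1}$, this gives
$$
\|\chi_{B_j}Q_{j-1}\xi\|^2\le
\frac2N\|\xi\|^2+\frac{N^3}4\|(Q_j-Q_{j-1})\xi\|^2 .
$$
The sum of the left-hand sides over $j$ is $\|\chi_BT^*\xi\|^2$, and the
projections $Q_j-Q_{j-1}$ are mutually orthogonal. So
$\beta_E(T)^2\le2L/N+N^3/4=\frac94N^3$, which proves the first claim.

Finally, insert $M$ zeros after each block of $m$ binary digits. The rows of
$E$ become some of the rows of $D_{(m+M)L}$. On these rows every cylinder of
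positive length is represented by $M+1$ columns. Thus $E$ is a submatrix of
$D_k$ for all large $k$, and the second claim follows.
\end{proof}

\subsection{Gluing of patterns}

The upper estimate is obtained by repeated use of one operation. Its proof
combines Theorem~\ref{arveson} with the usual averaging over random signs. For
related arguments see \cite{DL,ELT}.

\begin{lemma}\label{glue}
Let $E\subset I\times J$ be a pattern, and let $I=\bigsqcup_{i\in\mathbb Z}I_i$,
$J=\bigsqcup_{j\in\mathbb Z}J_j$. Denote by $E_{ij}$ the restriction of $E$ to
$I_i\times J_j$. Suppose that
\begin{itemize}
\item[\textup{(a)}] $E_{ij}$ is a triangle for $i\ne j$;
\item[\textup{(b)}] there is a triangle $F\subset I\times J$ that coincides
with $E$ on all $I_i\times J_j$ with $|i-j|>2$.
\end{itemize}
Then $\kappa^*(E)\le\max_i\kappa^*(E_{ii})+124$.
\end{lemma}

\begin{proof}
Let $\beta_E(T)\le1$. Denote by $\Delta_m$ the contraction that keeps the
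blocks with $i-j=m$ and deletes the others. The idempotent
$\Delta=\mathrm{id}-\sum_{|m|\le2}\Delta_m$ has norm at most $6$.

Each $\Delta_mT$ is a direct sum of blocks of $T$, and these can be
approximated separately. Hence
$$
\dist(\Delta_0T,\cS(E))\le\max_i\kappa^*(E_{ii}),\qquad
\dist(\Delta_mT,\cS(E))\le1\quad(m\ne0).
$$
It remains to prove that $\dist(\Delta T,\cS(E))\le120$.

We claim that $\beta_F(\Delta T)\le20$. Take a rectangle disjoint from $F$ and
split its sides according to the residues of $i$ and $j$ modulo $5$. Let
$A\times B$ be one of the $25$ parts. On it $i-j\equiv m\pmod 5$ for a fixed
$m$ with $|m|\le2$. So $\Delta$ keeps exactly those blocks of this part for
which $i\ne j+m$. For independent uniform signs $\eps_i$ put
$$
A_\eps=A\cap\bigcup_{\eps_i=1}I_i,\qquad
B_\eps=B\cap\bigcup_{\eps_{j+m}=-1}J_j .
$$
On $A_\eps\times B_\eps$ we have $|i-j|>2$, so by (b) this rectangle misses
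$E$. The identity
$$
\chi_A(\Delta T)\chi_B=4\,\mathbb E\,\chi_{A_\eps}T\chi_{B_\eps}
$$
shows that this part has norm at most $4$. A $5\times5$ block matrix with such
blocks has norm at most $20$, as claimed.

By Theorem~\ref{arveson}, $\dist(\Delta T,\cS(F))\le20$. The map $\Delta$
fixes $\Delta T$ and sends $\cS(F)$ into $\cS(E)$. This gives the bound
$6\cdot20=120$.
\end{proof}

\subsection{Planar patterns without deep trees}

Let $S=I\sqcup J$ be a finite subset of $\mathbb R^2$ in which no two points
have the same first or the same second coordinate. We call the points of $I$
rows and the points of $J$ columns. Write $x<y$ if $x_1<y_1$ and $x_2<y_2$.
The pattern of $S$ is
$$
E=\{(x,y)\in I\times J\colon x<y\}.
$$
We write $\kappa^*(S)$ for $\kappa^*(E)$, and similarly for subsets of $S$.

We shall use a second order on the plane:
$$
z\preceq z'\iff z_1\le z_1'\ \text{ and }\ z_2\ge z_2' .
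$$
Two distinct points of $S$ are comparable in exactly one of the two orders. The
infimum and supremum of a finite set $G$ with respect to $\preceq$ are the
north-west and south-east corners of its bounding box:
$$
\nw G=\bigl(\min_{w\in G}w_1,\ \max_{w\in G}w_2\bigr),\qquad
\se G=\bigl(\max_{w\in G}w_1,\ \min_{w\in G}w_2\bigr).
$$

\begin{defe}
A \emph{$0$-bush} is a set $\{x,y\}$ with $(x,y)\in E$. A \emph{$(k+1)$-bush}
is a set $G\cup G'\cup\{p\}$, where $G,G'$ are $k$-bushes with
$\se G\preceq\nw G'$, and the point $p$ is of one of two kinds: a column with
$p>w$ for all $w\in G\cup G'$, or a row with $p<w$ for all $w\in G\cup G'$.
\end{defe}

Every point of a bush $G$ is $<$-comparable with another point of $G$. Hence
$\nw G\notin G$. It follows that two bushes with $\se G\preceq\nw G'$ are
disjoint. Thus $G$ lies strictly to the left of $G'$ and strictly above it.

\begin{lemma}\label{bush}
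The pattern of a $k$-bush contains $D_a$ and the transpose of $D_b$ for some
$a,b\ge0$ with $a+b\ge k$.
\end{lemma}

\begin{proof}
This is clear for $k=0$. Consider a bush $G\cup G'\cup\{p\}$ in which $p$ is a
column. Let $(a,b)$ and $(a',b')$ be the numbers for $G$ and $G'$, and suppose
for definiteness that $a\le a'$. No pair in $E$ joins $G$ with $G'$, and $p$
is joined with all their rows. So two copies of $D_a$ together with $p$ form
$D_{a+1}$, and the pair $(a+1,b)$ works. If $p$ is a row, exchange the roles
of $a$ and $b$.
\end{proof}

We now bound $\kappa^*$ in the absence of large bushes. For the induction we
forbid only the bushes whose bounding boxes fit into a given region.

\begin{proposition}\label{planar}
Let $U\subset\mathbb R^2$ be a lower set and $V\subset\mathbb R^2$ an upper
set for $\preceq$, and let $S\subset U\cap V$. Suppose that no $k$-bush
$G\subset S$ has both $\se G\in U$ and $\nw G\in V$. Then
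$$
\kappa^*(S)\le c_k:=125+248k .
$$
In particular, this holds if $S$ contains no $k$-bush.
\end{proposition}

\begin{proof}
We argue by induction on $k$. The base case is included in the two steps
below.

\medskip
\emph{Step 1. If $\nw S\in V$ or $\se S\in U$, then
$\kappa^*(S)\le c_k-124$.}

Exchanging the coordinates preserves $<$ and reverses $\preceq$. So we may
assume that $\nw S\in V$. Then $\nw G\in V$ for every $G\subset S$, and hence
\begin{equation}\label{nobush}
\text{no $k$-bush $G\subset S$ has }\se G\in U .
\end{equation}
Put
$$
F=\{(x,y)\in I\times J\colon(y_1,x_2)\notin U\}.
$$
The columns of $F$ increase with $y_1$, so $F$ is a triangle. Also
$F\subset E$. Indeed, if $x_1>y_1$, then $(y_1,x_2)\preceq x\in U$. If
$x_2>y_2$, then $(y_1,x_2)\preceq y\in U$.

For $x<y$ we have $(y_1,x_2)=\se\{x,y\}$. So for $k=0$ condition
\eqref{nobush} gives $E=F$, and $\kappa^*(S)\le1=c_0-124$.

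Let $k\ge1$. For $z\in\mathbb R^2$ denote by $\ell(z)\ge0$ the largest length
$m$ of a chain of $(k-1)$-bushes $G_1,\dots,G_m\subset S$ such that
$$
\se G_t\preceq\nw G_{t+1}\quad(t<m),\qquad \se G_m\preceq z .
$$
The function $\ell$ is finite and nondecreasing for $\preceq$. Every
$(k-1)$-bush $G$ satisfies $\ell(\se G)>\ell(\nw G)$, since $G$ can be
appended to a chain for $\nw G$. Put $S_i=S\cap\{\ell=i\}$. The induction
hypothesis applies to $S_i$ with the lower set $\{\ell\le i\}$ and the upper
set $\{\ell\ge i\}$. It gives $\kappa^*(S_i)\le c_{k-1}$.

We check the conditions of Lemma~\ref{glue} for this partition. Let $x\in S_i$
be a row and $y\in S_j$ a column. If $i<j$, then $y\preceq x$ is impossible,
so $x<y$ is equivalent to $x_2<y_2$. If $i>j$, then $x\preceq y$ is
impossible, so $x<y$ is equivalent to $x_1<y_1$. This proves (a).

For (b) it suffices to show that $|\ell(x)-\ell(y)|\le2$ when
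$(x,y)\in E\setminus F$. In this case $x<y$ and $z=\se\{x,y\}\in U$.

Take a chain of $\ell(y)$ bushes for $y$. Each of their points $w$ satisfies
$w_2\ge y_2>x_2$. So $w\preceq x$ if $w_1<x_1$, and $w>x$ otherwise. The
bushes follow one another from left to right. Hence at most one of them has
points of both kinds. Also, at most one consists entirely of points $w>x$.
Indeed, two such bushes together with the row $x$ would form a $k$-bush $G$
with $\se G\preceq z$, contrary to \eqref{nobush}. The remaining bushes form a
chain for $x$. Thus $\ell(x)\ge\ell(y)-2$.

Now take a chain of $\ell(x)$ bushes for $x$. Their points satisfy
$w_1\le x_1<y_1$. So $w\preceq y$ if $w_2>y_2$, and $w<y$ otherwise. The same
argument, with the column $y$ in place of the row $x$, gives
$\ell(y)\ge\ell(x)-2$.

Lemma~\ref{glue} now yields $\kappa^*(S)\le c_{k-1}+124=c_k-124$.

\medskip
\emph{Step 2. The general case.}

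We cut $S$ by vertical and horizontal lines in turn. Put $R_1=S$. While $R_i$
is nonempty, let $a_i$ and $b_i$ be the least first and the least second
coordinate of its points, and define
$$
S_i=\begin{cases}
\{w\in R_i\colon(w_1,b_i)\in U\},&i\text{ odd},\\
\{w\in R_i\colon(a_i,w_2)\in V\},&i\text{ even},
\end{cases}
\qquad R_{i+1}=R_i\setminus S_i .
$$
For odd $i$ the set $S_i$ is an initial segment of $R_i$ in the first
coordinate. It contains the lowest point of $R_i$, and $\se S_i\in U$. For
even $i$ it is an initial segment in the second coordinate. It contains the
leftmost point of $R_i$, and $\nw S_i\in V$. So the process terminates, and
Step~1 gives $\kappa^*(S_i)\le c_k-124$ for all $i$.

Two different parts are separated by a vertical or a horizontal line. The
pattern between them is therefore empty or given by a single inequality. This
is condition (a).

Next, let $w\in S_i$ and $w'\in R_{i+2}$. We claim that $w<w'$. Suppose that
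$i$ is odd. Then $w_1<a_{i+1}\le w_1'$. If $w_2>w_2'$, then
$w\preceq(a_{i+1},w_2')$, so the latter point belongs to $V$. This would put
$w'$ into $S_{i+1}$, a contradiction. The case of even $i$ is symmetric.

Thus (b) holds for the triangle consisting of all pairs with the row in $S_i$,
the column in $S_j$ and $i<j$. Lemma~\ref{glue} gives $\kappa^*(S)\le c_k$.
\end{proof}

\subsection{From patterns to measure spaces}

Say that $Z$ \emph{contains $E\subset I\times J$ in blocks} if there are
disjoint sets $A_i\subset X$ ($i\in I$) and disjoint sets $B_j\subset Y$
($j\in J$), all of positive measure, with the following property. The
rectangle $A_i\times B_j$ lies in $Z$ for $(i,j)\in E$ and misses $Z$ for
$(i,j)\notin E$.

\begin{lemma}\label{blocks}
If $Z$ contains $E$ in blocks, then $\kappa(Z)\ge\kappa(E)$.
\end{lemma}

\begin{proof}
Choose unit vectors $e_i$ and $e_j'$ supported on $A_i$ and $B_j$. For a
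matrix $t$ put $T=\sum t_{ij}(\cdot,e_j')e_i$. The compression of an operator
from $\cS(Z)$ to these vectors belongs to $\cS(E)$. So
$\dist(T,\cS(Z))\ge\dist(t,\cS(E))$.

If $A\times B$ misses $Z$, then the rectangle
$$
\{i\colon A\cap A_i\ne\varnothing\}\times\{j\colon B\cap B_j\ne\varnothing\}
$$
misses $E$. Only the entries of $t$ in this rectangle contribute to
$\chi_AT\chi_B$. So $\beta_Z(T)\le\beta_E(t)$.
\end{proof}

Let $Z$ be given by \eqref{Z}. Composing with the arctangent, we may assume
that the four functions are bounded. Define $Z_n$ by the same formula with the
functions $\lfloor2^nf_i\rfloor$ and $\lfloor2^ng_i\rfloor$. The sets $Z_n$
decrease to $Z$.

The values of the rounded functions divide $X$ and $Y$ into finitely many
\emph{cells}, labelled by points of $\mathbb Z^2$. Let $E_n$ be the pattern
induced by $Z_n$ on the cells of positive measure. Then $\cS(Z_n)$ is the
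space of block matrices supported on $E_n$.

\begin{lemma}\label{round}
If $E_n$ contains $D_{2k+2}$, then $Z$ contains $D_k$ in blocks. The same
holds for the transposes.
\end{lemma}

\begin{proof}
For a pair of cells outside $E_n$, their product misses $Z$. For a pair in
$E_n$, the product lies in $Z$ if both inequalities between the labels are
strict. If one of them is an equality, we call the row \emph{bad} for the
column.

For any two rows of $D_{2k+2}$, each belongs to a column not containing the
other. So their labels are incomparable in the coordinatewise order, and
differ in both coordinates. Hence each column has at most two bad rows.

Regard the columns as vertices of the binary tree, and choose the root. For
each chosen vertex of level $2j<2k$, choose two of its four grandchildren that
contain none of its bad rows. For each chosen vertex of level $2k$, choose one
of its four rows that is not bad for it. The chosen rows and columns form a
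copy of $D_k$ without bad pairs. For the transposes, exchange rows and
columns.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{The upper estimate.} Let $d=d(Z)<\infty$. Then $Z$ contains neither
$D_{d+1}$ nor its transpose in blocks. By Lemma~\ref{round}, $E_n$ contains
neither $D_{2d+4}$ nor its transpose.

Shift the labels of the columns by $(\frac12,\frac12)$ and perturb all labels
slightly. This realizes $E_n$ as the pattern of a planar set with distinct
coordinates. By Lemma~\ref{bush} this set contains no $(4d+7)$-bush.
Proposition~\ref{planar} gives
$$
\kappa^*(E_n)\le125+248(4d+7)<2000(d+1).
$$

Let $\beta_Z(T)\le1$. Since $Z\subset Z_n$, we have $\beta_{E_n}(T)\le1$. So
there are operators $T_n\in\cS(Z_n)$ with $\|T-T_n\|\le2000(d+1)$. Let $T'$ be
a cluster point of this sequence in the weak operator topology. It satisfies
the same estimate and lies in every $\cS(Z_n)$.

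It remains to see that $T'\in\cS(Z)$. Let $A\times B$ miss $Z$. By Luzin's
theorem, $A$ and $B$ are exhausted in measure by compact sets $A'$ and $B'$ on
which the functions $f_i$ and $g_i$ are continuous. The positive continuous
function $\max_i(f_i(x)-g_i(y))$ is bounded away from zero on $A'\times B'$.
Hence this rectangle misses $Z_n$ for large $n$, and
$\chi_{A'}T'\chi_{B'}=0$. Passing to the limit, we get $\chi_AT'\chi_B=0$.

\emph{The lower estimates.} Suppose that $d(Z)\ge2k+2$. Almost every point
lies only in cells of positive measure. So there are finitely many such points
on which $\chi_Z$ gives $D_{2k+2}$ or its transpose. For large $n$ the
function $\chi_{Z_n}$ gives the same matrix on them. Its rows are distinct and
its columns are distinct, so it is a submatrix of $E_n$.

By Lemma~\ref{round}, $Z$ contains $D_k$ or its transpose in blocks. By
Lemma~\ref{blocks}, $\kappa(Z)\ge\kappa(D_k)$. If $d(Z)=\infty$, then
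Lemma~\ref{tree} gives $\kappa(Z)=\infty$.

If the measures have no atoms, the blocks can be split, so rows and columns
can be repeated freely. For $k\ge32$ take the largest $N=2^m$ with $N^5\le k$.
Then $mN^4\le k$, and Lemma~\ref{tree} gives
$$
\kappa(Z)\ge\tfrac23\sqrt N\ge\tfrac13k^{1/10}.
$$
This proves the last assertion for $d(Z)\ge66$. For $1\le d(Z)<66$ it suffices
to note that $\cS(Z)$ is a proper subspace, so that $\kappa(Z)\ge1$.
\end{proof}

Lemmas \ref{tree} and \ref{blocks} apply to sets of any width, but
Proposition~\ref{planar} depends on the geometry of the plane. We do not
obtain a criterion for intersections of three or more triangles.

\section{Applications: nest algebras, nuclear kernels and Hankel operators}

\subsection{Tensor products of nest algebras}

\begin{theorem}\label{tensor}
Let $\mathcal T_1,\mathcal T_2$ be nest algebras on separable Hilbert spaces.
Suppose that the smaller of the two nests has $n+1$ elements,
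$2\le n\le\infty$. Then the distance constant $\kappa$ of the weak* closed
tensor product of $\mathcal T_1$ and $\mathcal T_2$ satisfies
$$
c\log n\le\kappa\le C\log n
$$
with absolute constants $c,C>0$. In particular, this algebra is hyperreflexive
if and only if one of the nests is finite.
\end{theorem}

\begin{proof}
Realize $\mathcal T_i$ as the space of operators supported on a triangle
$\{f_i(x)\le f_i(y)\}\subset X_i\times X_i$. By the tensor product formula for
nest algebras \cite{GHL}, our algebra is $\cS(Z)$, where $Z$ is given by
\eqref{Z} with $X=Y=X_1\times X_2$ and $g_i=f_i$.

As in Lemma~\ref{round}, each function $f_i$ takes distinct values on the
$2^k$ rows of a copy of $D_k$, and on the $2^k$ columns of a copy of its
transpose. For finite $n$ one of these functions takes only $n$ values outside
a null set. So $d(Z)\le\log_2n$, and the upper bound follows from
Theorem~\ref{main}.

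Now let $2\cdot4^L\le n$. Choose sets $X_i^1,\dots,X_i^{2\cdot4^L}\subset X_i$
of positive measure such that all values of $f_i$ on each set are smaller than
all its values on the next one. Let $s_1(p)$ and $s_2(p)$ be the positions of
an element $p$ in the two linear orders of Lemma~\ref{lex}. The sets
$$
A_p=X_1^{2s_1(p)}\times X_2^{2s_2(p)},\qquad
B_q=X_1^{2s_1(q)-1}\times X_2^{2s_2(q)-1}
$$
show that $Z$ contains the pattern of that lemma in blocks. Hence
$\kappa\ge(L+1)/173$.
\end{proof}

The depth of a set does not change when $X$ and $Y$ are multiplied by an
auxiliary probability space. So Theorem~\ref{main} also shows that a
hyperreflexive space of width two remains hyperreflexive after tensoring with
the algebra of all operators on $\ell^2$.

\subsection{Decompositions of nuclear kernels}

We return to the question of the introduction. Combining Theorem~\ref{main}
with Proposition~\ref{duality} and the synthesis theorem quoted there, we
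obtain the following answer.

\begin{corollary}
For a set $Z$ of width two the following are equivalent:
\begin{itemize}
\item[\textup{(i)}] every nuclear kernel vanishing on $Z$ has a representation
\eqref{kernel} in which all terms vanish on $Z$;
\item[\textup{(ii)}] the depth of $Z$ is finite.
\end{itemize}
\end{corollary}

For example, there is a nuclear operator in $L^2([0,1]^2)$ whose kernel
vanishes on $\{x_1\le y_1,\ x_2\le y_2\}$ and has no such representation. It
is nevertheless a limit, in the nuclear norm, of finite sums of rank one
kernels vanishing on this set.

\subsection{Hankel operators in two variables}

Nehari's theorem expresses the distance from a function on the circle to
$H^\infty$ as the norm of a Hankel operator. On the torus $\mathbb T^2$ the
Hankel operator associated with the positive quadrant does not control this
distance \cite{BT,FS}. For matrix functions we can show that the Hankel
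operators of all staircases together do not control it uniformly in the size
of the matrix.

A \emph{staircase} is a set $\Lambda\subset\mathbb Z^2$ with
$\Lambda+\mathbb Z_+^2\subset\Lambda$. Let $P_\Lambda$ be the projection onto
the vector functions with spectrum in $\Lambda$, and let $M_\varphi$ be the
operator of multiplication by $\varphi$.

\begin{corollary}
For every $n\ge2$ there is a trigonometric polynomial $\varphi$ on
$\mathbb T^2$, with $n^2\times n^2$ matrix coefficients and of degree less
than $n$ in each variable, such that
$$
\sup_\Lambda\|(1-P_\Lambda)M_\varphi P_\Lambda\|\le1,\qquad
\dist(\varphi,H^\infty)\ge c\log n .
$$
Here the supremum is over all staircases, and $c>0$ is an absolute constant.
\end{corollary}

\begin{proof}
Let $E$ be the coordinatewise order on $\{1,\dots,n\}^2$. By
Theorem~\ref{tensor} there is a matrix $T$ with $\beta_E(T)\le1$ and
$\dist(T,\cS(E))\ge c\log n$. Put $\varphi(z)=(z^{y-x}T_{xy})_{x,y}$.

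For each $k\in\mathbb Z^2$ the span of the vectors $z^{k-x}e_x$ reduces both
$M_\varphi$ and $P_\Lambda$. On this span $M_\varphi$ acts as $T$, and
$P_\Lambda$ acts as the indicator of the lower set
$\{x\colon k-x\in\Lambda\}$. This gives the first inequality.

The map $\psi\mapsto\int_{\mathbb T^2}(z^{x-y}\psi_{xy}(z))_{x,y}$, with
integration against Haar measure, is an average of unitary conjugations and
hence a contraction. It sends $\varphi$ to $T$ and $H^\infty$ into $\cS(E)$.
This gives the second inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHMR} J.~Agler, J.~W.~Helton, S.~McCullough, L.~Rodman, Positive
semidefinite matrices with a given sparsity pattern,
\emph{Linear Algebra Appl.} 107 (1988), 101--149.

\bibitem{A1} W.~Arveson, Operator algebras and invariant subspaces,
\emph{Ann. of Math.} 100 (1974), 433--532.

\bibitem{A2} W.~Arveson, Interpolation problems in nest algebras,
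\emph{J. Funct. Anal.} 20 (1975), 208--233.

\bibitem{A3} W.~Arveson, \emph{Ten Lectures on Operator Algebras},
CBMS Regional Conf. Ser. in Math. 55, Amer. Math. Soc., 1984.

\bibitem{BT} M.~Bakonyi, D.~Timotin, On a conjecture of Cotlar and Sadosky on
multidimensional Hankel operators, \emph{C. R. Acad. Sci. Paris S\'er. I}
325 (1997), 1071--1075.

\bibitem{D} K.~R.~Davidson, \emph{Nest Algebras}, Pitman Res. Notes Math.
Ser. 191, Longman, 1988.

\bibitem{DL} K.~R.~Davidson, R.~H.~Levene, 1-hyperreflexivity and complete
hyperreflexivity, \emph{J. Funct. Anal.} 235 (2006), 666--701.

\bibitem{DO} K.~R.~Davidson, M.~S.~Ordower, Some exact distance constants,
\emph{Linear Algebra Appl.} 208/209 (1994), 37--55.

\bibitem{DP} K.~R.~Davidson, S.~C.~Power, Failure of the distance formula,
\emph{J. London Math. Soc.} (2) 32 (1985), 157--165.

\bibitem{DJ} S.~Dyatlov, L.~Jin, Resonances for open quantum maps and a
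fractal uncertainty principle, \emph{Comm. Math. Phys.} 354 (2017), 269--316.

\bibitem{ELT} G.~K.~Eleftherakis, R.~H.~Levene, I.~G.~Todorov, Schur
idempotents and hyperreflexivity, \emph{Israel J. Math.} 215 (2016), 317--337.

\bibitem{EKS} J.~A.~Erdos, A.~Katavolos, V.~S.~Shulman, Rank one subspaces of
bimodules over maximal abelian selfadjoint algebras, \emph{J. Funct. Anal.}
157 (1998), 554--587.

\bibitem{FS} S.~H.~Ferguson, C.~Sadosky, Characterizations of bounded mean
oscillation on the polydisk in terms of Hankel operators and Carleson
measures, \emph{J. Anal. Math.} 81 (2000), 239--267.

\bibitem{GHL} F.~Gilfeather, A.~Hopenwasser, D.~R.~Larson, Reflexive algebras
with finite width lattices: tensor products, cohomology, compact
perturbations, \emph{J. Funct. Anal.} 55 (1984), 176--199.

\bibitem{L} D.~R.~Larson, Hyperreflexivity and a dual product construction,
\emph{Trans. Amer. Math. Soc.} 294 (1986), 79--88.

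\bibitem{ST} V.~Shulman, L.~Turowska, Operator synthesis. I. Synthetic sets,
bilattices and tensor algebras, \emph{J. Funct. Anal.} 209 (2004), 293--331.

\bibitem{T} I.~G.~Todorov, Spectral synthesis and masa-bimodules,
\emph{J. London Math. Soc.} (2) 65 (2002), 733--744.

\bibitem{VZP1} A.~M.~Vershik, P.~B.~Zatitskiy, F.~V.~Petrov, Virtual
continuity of measurable functions of several variables and embedding
theorems, \emph{Funct. Anal. Appl.} 47 (2013), 165--173.

\bibitem{VZP2} A.~M.~Vershik, P.~B.~Zatitskiy, F.~V.~Petrov, Virtual
continuity of measurable functions and its applications,
\emph{Russian Math. Surveys} 69 (2014), 1031--1063; arXiv:1410.0898.

\end{thebibliography}
\end{document}
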